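\documentclass[11pt, oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[breaklinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollaryx}[theoremx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
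\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\FL}{\mathrm{FL}}
\newcommand{\LG}{\mathrm{LG}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Wr}{Wr}

\title[$p$-adic distribution of zeros of eigenforms]{On the $p$-adic distribution of zeros of Hecke eigenforms on Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a Shimura variety of Hodge type, at a prime of good ordinary reduction, we show that the zero divisors of Hecke eigenforms of weight $k \to \infty$ equidistribute $p$-adically to the curvature of the Hodge--Tate metric if and only if their slopes are $o(k)$. This determines the limit for Siegel Eisenstein series in every genus and at every prime.
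\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A holomorphic automorphic form of weight $k$ is a section of the $k$-th power of an ample line bundle, and one can ask where its divisor goes as $k \to \infty$. For cuspidal Hecke eigenforms over $\mathbb{C}$, the divisors are expected to equidistribute to the curvature of the Petersson metric. On the modular curve, Rudnick \cite{Rudnick} deduced this from holomorphic quantum unique ergodicity, which was then proved by Holowinsky--Soundararajan \cite{HS}. Marshall \cite{Marshall} treated Hilbert modular varieties, and J\"a\"asaari--Lester--Saha \cite{JLS} treated Saito--Kurokawa lifts under the generalised Riemann hypothesis. Eisenstein series behave differently: in level one their zeros lie on a geodesic arc \cite{RSD}.

Eigenforms are defined over number fields, so the same problem makes sense at a finite place $p$. Over $\Cp$ the Hodge bundle has a natural metric, obtained from the standard metric on a flag variety by means of the Hodge--Tate period map. In this article we determine, for Shimura varieties of Hodge type of any dimension, exactly which sequences of eigenforms have divisors equidistributing to the curvature of this metric. The answer depends only on the valuation of one Hecke eigenvalue at $p$. It follows from a lower bound for the size of an eigenform on any fixed open set, which is linear in the slope and logarithmic in the weight.

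The result has two limitations. We need a condition on $p$ which ensures that the reduction has ordinary points (it is empty for Siegel modular varieties). Also, when the slope is comparable to the weight we show that the divisors do not converge to this curvature, but we do not identify their limits.

\subsubsection{Zeros of modular forms over \texorpdfstring{$\Cp$}{Cp}}

We are not aware of a published limit theorem for the $p$-adic zeros of eigenforms. The closest work known to us is the following.
\begin{itemize}
    \item Katz \cite{Katz81} and Bannai--Kobayashi \cite{BK} bound from below the $p$-adic valuations of Eisenstein series at supersingular CM points, by quantities growing like $pk/(p^2-1)$. Advocaat--Kiming--Wiese \cite{AKW} bound the rate of overconvergence of the Eisenstein family. These results concern the modular curve, and they do not exclude that zeros cluster in small supersingular discs.
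    \item Calegari \cite{Calegari}, following Blasius, compares $\log|U_p|$ with the Laplacian and asks for $p$-adic analogues of the results of arithmetic quantum chaos (see also \cite{Vonk}). His questions concern overconvergent forms of fixed weight, whereas ours concern growing weight.
    \item Herrero--Menares--Rivera-Letelier \cite{HMR} and Disegni \cite{Disegni} prove equidistribution theorems for CM points on $p$-adic modular and Shimura curves.
\end{itemize}

\subsection{Statement of the results}

Fix a prime $p$ and an isomorphism $\mathbb{C} \cong \Cp$. Let $(G, \mathscr{D})$ be a Shimura datum of Hodge type with $d = \dim \mathscr{D} \geq 1$, and let $K = K^pK_p \subset G(\mathbb{A}_f)$ be a compact open subgroup with $K^p$ sufficiently small.

\begin{assumption} \label{MainAssumption}
The following hold throughout the article.
\begin{enumerate}
    \item $K_p$ is hyperspecial, and $p$ is odd unless $(G, \mathscr{D})$ is a Siegel datum.
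    \item The completion of the reflex field in $\Cp$ is $\Qp$.
\end{enumerate}
\end{assumption}

Let $\Sh$ be the Shimura variety of level $K$ over $\Cp$, and $\omega$ the Hodge line bundle for a symplectic embedding as in \S\ref{ShimuraSubSec}. Let $T$ be the Hecke operator at $p$ attached to the Hodge cocharacter (\S\ref{HeckeSubSec}). For Siegel modular forms of genus $g$, it is $p^{g(g+1)/2}$ times the classical operator $T(p)$. The correspondence $T$ permutes the connected components of $\Sh$, and we let $S$ be the union of the components in one orbit. By an \emph{eigenform} of weight $k$ we mean a section $f$ of $\omega^k$ over $S$, holomorphic at the boundary and non-zero on each component, such that $Tf = \lambda f$ for some $\lambda \in \Cp$. Its \emph{slope} is $h(f) = v(\lambda) \in [0, \infty]$.

If $A$ is an abelian variety over a complete algebraically closed extension $\Omega$ of $\Cp$, the Hodge--Tate sequence embeds $\Lie A$ in $T_pA \otimes \Omega$. The lattice $T_pA \otimes \OO_{\Omega}$ therefore gives a norm on $\det \Lie A$. The dual norms form the \emph{Hodge--Tate metric} $\| \cdot \|$ on $\omega$ over the Berkovich space $S^{\an}$, whose unit ball is the integral structure studied in \cite{Scholze} and \cite{PS}. We write $\theta$ for its curvature. For a connected component $X \subset S$ and $\xi \in X^{\an}$, set
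\[
\|f\|_X = \sup_{X^{\an}} \|f\|, \quad \quad u_f(\xi) = \log_p \frac{\|f\|_X}{\|f\|(\xi)} \geq 0 .
\]
A point $\xi$ is \emph{divisorial} if its residue field has transcendence degree $d$ over $\overline{\mathbb{F}}_p$. Examples are the Gauss point of an arbitrarily small polydisc, and the point $\xi_X$ given by the generic point of the reduction of $X$ modulo $p$.

\begin{theoremx} \label{ThmA}
\begin{enumerate}
    \item For every divisorial point $\xi \in S^{\an}$ there is a constant $C_{\xi}$ such that
    \[
    u_f(\xi) \leq C_{\xi}\left( h(f) + \log k \right)
    \]
    for all $k \geq 2$ and all eigenforms $f$ of weight $k$.
    \item There is a constant $C$ such that, for all such $k$ and $f$,
    \[
    \min(h(f), k) \leq C \left( \max_X u_f(\xi_X) + \log k \right).
    \]
\end{enumerate}
\end{theoremx}

In particular, on any fixed non-empty open subset of $X(\Cp)$ an eigenform attains a fraction $p^{-O(h(f))}k^{-O(1)}$ of its supremum. For arbitrary forms one can only expect $p^{-O(k)}$. Part (1) resembles the doubling inequality of Donnelly--Fefferman \cite{DF} for eigenfunctions of the Laplacian.

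By the Poincar\'e--Lelong formula, $-u_f/k$ is the potential of $k^{-1}\Div(f)$ relative to $\theta$, normalised to have supremum zero on each component. We say that the divisors of a sequence of forms $f_n$ of weights $k_n$ \emph{equidistribute to $\theta$} if $u_{f_n}/k_n \to 0$ at every divisorial point. This is the usual weak topology of non-archimedean pluripotential theory (cf.\ \cite{BFJ}), and it implies convergence against test forms (\S\ref{TestSubSec}).

\begin{corollaryx} \label{CorB}
Let $f_n$ be eigenforms of weights $k_n \to \infty$. Their divisors equidistribute to $\theta$ if and only if $h(f_n)/k_n \to 0$. Moreover, for every test form $\alpha$ and every eigenform $f$ of weight $k \geq 2$,
\[
\frac{1}{k} \langle \Div(f), \alpha \rangle = \langle \theta, \alpha \rangle + O_{\alpha}\left( \frac{h(f) + \log k}{k} \right).
\]
\end{corollaryx}

Let $E_k$ denote the Siegel Eisenstein series of genus $g$, level one and even weight $k > g+1$, viewed on a Siegel modular variety of level $N \geq 3$ prime to $p$.

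\begin{corollaryx} \label{CorC}
\begin{enumerate}
    \item For every $g$ and every $p$, the divisors of the $E_k$ equidistribute to $\theta$, with error $O(k^{-1}\log k)$ against each test form.
    \item For each $x \in S(\mathbb{C})$, an eigenform $f$ of weight $k \geq 2$ vanishes at $x$ to order $O_x(h(f) + \log k)$. In particular, $E_k$ vanishes to order $O_x(\log k)$ at any point $x$ of the Siegel upper half-space.
\end{enumerate}
\end{corollaryx}

The form $Tf$ is a finite sum of terms $f_L$ indexed by isogenies, and the main difficulty is to show that these terms cannot cancel to high order. We do this in three steps.
\begin{enumerate}
    \item Each $L$ determines an open cell of the flag variety, with an equation $e_L$ for its complement. Near the preimage of the tube of this cell, $f_L$ is bounded by $e_L^k$. Away from this preimage, it is exponentially small.
    \item Every connected component of such a preimage contains an ordinary point. If the slope is small, a Harnack inequality then shows that $f_L$ has the same size as $e_L^k$ there, up to a subexponential factor.
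    \item Different cells have different complements, so the $f_L$ decay in different directions. This gives lower bounds for their Wronskians. The loss is the $p$-adic valuation of a non-zero integer of size $O(k)$, which accounts for the term $\log k$.
\end{enumerate}

\begin{remark}
Estimating an eigenform through its Hecke equation goes back to the analytic continuation method of Buzzard \cite{Buzzard}. Our Harnack inequality is a form of Izumi's theorem, as used in \cite{BFJ}. Bounding the cancellation in a sum by a Wronskian is Cartan's method, in the form used by Brownawell--Masser \cite{BM}. Amini \cite{Amini} uses Wronskians on Berkovich curves in residue characteristic zero.
\end{remark}

\begin{remark}
We describe $\theta$ on the modular curve, as an illustration which is not used below. Let $\mathrm{Ha}$ be a local lift of the Hasse invariant. By the theory of the canonical subgroup \cite{Katz73}, an integral generator of $\omega$ has norm $p^{a/(p-1)}$ with $a = \min(v(\mathrm{Ha}), p/(p+1))$. Hence $\theta$ puts mass $1/(p-1)$ at the Gauss point of each disc $v(\mathrm{Ha}) \geq p/(p+1)$, and no mass at $\xi_X$.
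\end{remark}

\subsection{Notation}

\begin{itemize}
    \item The valuation on $\Cp$ satisfies $v(p) = 1$, and $|x| = p^{-v(x)}$. We write $\kappa = \overline{\mathbb{F}}_p$ for the residue field and $\breve{\mathbb{Q}}_p \subset \Cp$ for the completed maximal unramified extension of $\Qp$. We fix a generator of $\Zp(1)$ and omit Tate twists.
    \item Analytic spaces are Berkovich spaces over $\Cp$.
    \item The letters $C$ and $c$ denote positive constants which may change from line to line. They may depend on $S$, $p$ and the model chosen in \S\ref{ModelSection}, but never on $f$ or $k$.
\end{itemize}

\section{Preliminaries}

\subsection{Shimura varieties} \label{ShimuraSubSec}

Write $K_p = \cG(\Zp)$, with $\cG$ a reductive model of $G$ over $\Zp$. By \cite[\S 2.3]{Kisin} and Zarhin's trick, there is a self-dual symplectic lattice $V$ of some rank $2g$ and an embedding of Shimura data $G \hookrightarrow \GSp(V_{\mathbb{Q}})$ which extends to a closed immersion $\cG \hookrightarrow \GSp(V_{\Zp})$. We fix such an embedding, taking the identity in the Siegel case. ``Sufficiently small'' means that $K^p$ is neat and lies in the principal congruence subgroup of some level $N \geq 3$ prime to $p$.

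Let $\cA^*$ be the minimal compactification over $\Zp$ of the Siegel modular variety of level $N$, with its ample line bundle $\omega$ \cite{FC}. Let $\cA^*_m$ be the minimal compactification of level $Np^m$ over $\Cp$, and let $\Sh_m \to \Sh$ be the cover of full level $p^m$. If $Y$ is a union of connected components of $\Sh_m$, we write $Y^*$ for the normalisation of $\cA^*_m$ in $Y$. It is normal and projective, and $\omega$ is ample on it. A \emph{form of weight $k$} on $Y$ is an element of $H^0(Y^*, \omega^k)$. A point of an analytic space over $(\cA_0^*)^{\an}$ is \emph{ordinary} if the Hasse invariant does not vanish at its reduction in $\cA^*_{\kappa}$.

\begin{proposition} \label{GaussProp}
Let $X$ be a connected component of $\Sh$. There is a unique point $\xi_X \in X^{\an}$ whose reduction in $\cA^*_{\kappa}$ has closure of dimension at least $d$. It is divisorial, and the abelian variety at $\xi_X$ has good reduction.
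\end{proposition}
\begin{proof}
By \cite{Kisin} and \cite[Theorems 1 and 2]{MP} (or \cite{FC} in the Siegel case), $\Sh$ has a smooth integral model which is finite over the Siegel moduli space, and this model has a smooth projective toroidal compactification mapping to $\cA^*$, with boundary a relative divisor. Over $\OO_{\Cp}$, the connected component of the compactification containing $X$ is smooth and proper, so its special fibre is irreducible of dimension $d$. Let $\xi_X$ be the unique point which reduces to the generic point of this fibre. It has the stated properties, and the reduction of any other point has closure of dimension less than $d$.
\end{proof}

\subsection{The Hecke operator} \label{HeckeSubSec}

By Assumption \ref{MainAssumption}, the conjugacy class of Hodge cocharacters contains a cocharacter $\mu$ of $\cG$ defined over $\Zp$. Its weight spaces give a decomposition $V_{\Zp} = V_0 \oplus V_1$ into Lagrangians.

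\begin{definition}
Let $\Sigma$ be the orbit of the Lagrangian $V_0/p \subset V/p$ under $\cG(\Fp)$. For each $L \in \Sigma$, fix $\gamma_L \in K_p$ such that $L$ is the reduction of $\gamma_L V_0$.
\end{definition}

Let $t = p^{-1}\mu(p) \in G(\Qp)$. The elements $\gamma_L t$ represent $K_ptK_p/K_p$. For $m \geq 1$ they define finite \'etale maps $\Sh_m \to \Sh$, which we write as $y \mapsto y_L$. If $A$ is the abelian variety at $y$, then $L$ is a subgroup of $A[p]$ and the abelian variety at $y_L$ is $A/L$. If the level structure is lifted to $T_pA \cong V_{\Zp}$, then
\begin{equation} \label{TateEqn}
T_p(A/L) = p^{-1}\gamma_LV_0 \oplus \gamma_LV_1 .
\end{equation}
Let $\phi_L \colon A \to A/L$ be the quotient map. For a form $f$ of weight $k$ on $\Sh$, we define
\[
f_L(y) = \phi_L^* f(y_L), \quad \quad Tf = \sum_{L \in \Sigma} f_L .
\]
Each $f_L$ is a section of $\omega^k$ over $\Sh_m$, and $Tf$ descends to $\Sh$.

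The group $G(\mathbb{A}_f)$ acts on the set of connected components of the Shimura tower through an abelian quotient \cite[\S 2.1]{Deligne}. Hence there is a permutation $\tau$ of $\pi_0(\Sh)$ such that $y_L \in \tau X$ for all $L$, whenever $y$ lies above $X$. Thus $(Tf)|_X$ depends only on $f|_{\tau X}$.

\begin{lemma} \label{GaussHeckeLemma}
If $y \in \Sh_m^{\an}$ is ordinary and lies above $\xi_X$, then $y_L = \xi_{\tau X}$ for all $L \in \Sigma$.
\end{lemma}
\begin{proof}
Let $\overline{A}$ and $\overline{B}$ be the reductions of the abelian varieties at $y$ and $y_L$. They are ordinary, and $\overline{A}$ is a quotient of $\overline{B}$ by a subgroup scheme of $\overline{B}[p]$. For an ordinary abelian variety over an algebraically closed field, these subgroup schemes do not change under extension of the field. The same holds for polarisations and level structures. So the moduli point of $\overline{A}$ is algebraic over that of $\overline{B}$. The latter therefore has transcendence degree at least $d$, and Proposition \ref{GaussProp} applies.
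\end{proof}

\section{Open cells in the flag variety}

Let $\LG$ be the Lagrangian Grassmannian of $V_{\Zp}$, and let $\OO(1)$ be the dual of the determinant of the tautological subbundle $W$. Let $P$ and $Q$ be the stabilisers in $\cG$ of $V_1$ and $V_0$. These are the opposite parabolic subgroups defined by $\mu$. The orbit of $V_1$ is a closed subscheme
\[
\FL = \cG/P \subset \LG,
\]
which is smooth of relative dimension $d$ with geometrically irreducible fibres.

\begin{definition}
For a Lagrangian direct summand $\Lambda \subset V_{\Zp}$, let $e_{\Lambda} \in H^0(\LG, \OO(1))$ be the determinant of $W \to (V_{\Zp}/\Lambda) \otimes \OO$, with respect to a fixed basis of $V_{\Zp}/\Lambda$. For $L \in \Sigma$, set $e_L = e_{\gamma_LV_0}$ and let $\FL_L \subset \FL$ be the locus where $e_L$ does not vanish.
\end{definition}

\begin{lemma} \label{CellLemma}
\begin{enumerate}
    \item $\FL_L$ is isomorphic to $\mathbb{A}^d_{\Zp}$.
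    \item The open subschemes $\FL_L$ cover $\FL$.
    \item If $L \neq L'$, the rational function $e_{L'}/e_L$ on $\FL_{\kappa}$ is not constant.
\end{enumerate}
\end{lemma}
\begin{proof}
A Lagrangian is transverse to $V_0$ if and only if it tends to $V_1$ under $\mu(z)$ as $z \to \infty$. In $\FL$, the set of such points is the open cell $\FL^{\circ} = QP/P$, which is isomorphic to the unipotent radical of $Q$. Since $\FL_L = \gamma_L \FL^{\circ}$, this proves (1). It also shows that $V_1$ is the only point of $\FL^{\circ}$ fixed by $\mu$.

For (2), choose opposite Borel subgroups $B \subset P$ and $B^- \subset Q$ over $\Fp$. It is enough to show that the $\cG(\Fp)$-translates of $B^-B/B$ cover $(\cG/B)_{\kappa}$, and for this we may assume that $\cG$ is semisimple and simply connected. Let $D$ be the reduced complement of $B^-B/B$. The line bundle $\OO((p-1)D)$ is globally generated, and its space of sections is the Steinberg module \cite[II.3.18]{Jantzen}. This module is irreducible under $\cG(\Fp)$ by Steinberg's restriction theorem \cite[\S 13]{Steinberg}. It is therefore spanned by the translates of the section with divisor $(p-1)D$, so these translates have no common zero.

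For (3), we work over $\kappa$. Let $Q'$ be the reduced stabiliser of $\FL^{\circ}$. It contains $Q$, so it is generated by $Q$ and by the Weyl representatives that it contains, for a maximal torus through which $\mu$ factors. Such a representative sends $V_1$ to a point of $\FL^{\circ}$ fixed by the torus, hence to $V_1$. So it lies in the Levi subgroup $P \cap Q$, and $Q' = Q$. If $e_{L'}/e_L$ is constant, then $\gamma_L^{-1}\gamma_{L'}$ reduces to an element of $Q' = Q$, which gives $L = L'$.
\end{proof}

\section{Pullbacks to analytic Shimura varieties}

\subsection{The Hodge--Tate period map}

Let $\cA^*_{\infty}$ be the perfectoid Siegel modular variety of tame level $N$. We only use its points of rank one, which form the compact space $\varprojlim_m (\cA^*_m)^{\an}$. We give $\OO(1)$ the metric on $\LG^{\an}$ defined by its model over $\Zp$.

\begin{theorem}[{\cite[Theorem III.3.18, Lemma III.3.19]{Scholze}, \cite[\S 2.1]{CS}}] \label{HTThm}
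There is a $\GSp(V_{\Qp})$-equivariant map $\pi_{\HT} \colon \cA^*_{\infty} \to \LG^{\an}$, which away from the boundary sends $A$ to the subspace $\Lie A$ of $T_pA \otimes \Omega = V \otimes \Omega$. It has the following properties.
\begin{enumerate}
    \item The tautological isomorphism $\omega \cong \pi_{\HT}^*\OO(1)$ extends over the boundary.
    \item For each Lagrangian direct summand $\Lambda \subset V_{\Zp}$, the locus $\|e_{\Lambda}\| = 1$ is affinoid perfectoid. It is the preimage of an affinoid in $(\cA^*_m)^{\an}$ for all large $m$, and functions from these affinoids are dense in its ring of functions.
    \item A point is ordinary if and only if its image lies in $\LG(\Qp)$.
    \item The space $\varprojlim_m \Sh_m^{\an}$ is mapped into $\FL^{\an}$.
\end{enumerate}
\end{theorem}

Here and below, we write $e_{\Lambda}$ for $\pi_{\HT}^*e_{\Lambda}$. The metric on $\OO(1)$ is invariant under $\GSp(V_{\Zp})$, so its pullback descends to a continuous metric on $\omega$ at every finite level. This is the Hodge--Tate metric of the introduction.

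From now until \S\ref{FinalSection} we fix a connected component $X \subset \Sh$, and a compatible system of connected components $Y_m \subset \Sh_m$ above it. Let $Y^*_{\infty} = \varprojlim_m (Y_m^*)^{\an}$. The complement of the boundary is dense in this compact space, so $\pi_{\HT}(Y^*_{\infty}) \subset \FL^{\an}$.

\subsection{Approximation at finite level}

The following forms are Scholze's ``fake Hasse invariants''.

\begin{proposition} \label{ApproxProp}
There are integers $m, w \geq 1$ and forms $H_L$ of weight $w$ on $Y_m$, for $L \in \Sigma$, which are defined over a finite extension of $\Qp$ and satisfy
\begin{equation} \label{ApproxEqn}
\| H_L - e_L^w \| \leq p^{-1} \quad \text{ on } Y^*_{\infty} .
\end{equation}
In particular, $\max_L \|H_L\| = 1$ at every point of $(Y^*_m)^{\an}$.
\end{proposition}
\begin{proof}
We argue on the Siegel variety, as in the proof of \cite[Theorem IV.3.1]{Scholze}. Choose a finite set of Lagrangians $\Lambda$, containing the $\gamma_LV_0$, such that the loci $\|e_{\Lambda}\| = 1$ cover $\LG^{\an}$. By Theorem \ref{HTThm}(2), for large $m$ these loci come from affinoids covering $(\cA_m^*)^{\an}$, and on each of them all the $e_{\Lambda}$ can be approximated to within $p^{-1}$ by sections of level $p^m$. From these data, \cite[Lemma II.1.1]{Scholze} produces a projective formal model of $\cA^*_m$, an ample model $\mathfrak{L}$ of $\omega$ which induces the Hodge--Tate metric, and global sections of $\mathfrak{L}/p$ congruent to the $e_{\Lambda}$. By Serre vanishing, their $w$-th powers lift to sections of $\mathfrak{L}^w$ for large $w$. These lifts are algebraic by GAGA. We approximate them by forms defined over a finite extension of $\Qp$ and pull back to $Y^*_m$. The last assertion follows from Lemma \ref{CellLemma}(2).
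\end{proof}

We fix these choices and write $Y = Y_m$. Since $\omega$ is ample, the $H_L$ define a finite morphism from $Y^*$ to the projective space $\mathbb{P}^{\Sigma}$ with coordinates indexed by $\Sigma$. The Hodge--Tate metric on $\omega^w$ is the pullback of the standard metric.

\begin{remark} \label{ModelMetricRemark}
Let $\sigma_j$ be the elementary symmetric functions of all the conjugates of all the $H_L$ under $\operatorname{Gal}(Y/X)$. These are forms on $X$, and $\max_j \|\sigma_j\|^{1/j} = 1$ everywhere. So the Hodge--Tate metric is a semipositive model metric on $X^*$ (cf.\ \cite{PS}).
\end{remark}

\begin{lemma} \label{UpperBoundLemma}
Let $f$ be a form of weight $k$ on $\tau X$ with $\|f\|_{\tau X} \leq 1$. Then $f_L$ is a form on $Y$, and for $y \in Y^{\an}$ one has
\[
\|f_L\|(y) \leq \max\left( \|H_L\|(y), p^{-1} \right)^{k/w} .
\]
If $\|H_L\|(y) = 1$, then $\|f_L\|(y) = \|f\|(y_L)$. In particular, $Tf$ is a form on $X$ with $\|Tf\|_X \leq 1$.
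\end{lemma}
\begin{proof}
Lift $y$ to $Y^*_{\infty}$, and let $x \in \det \Lie A \subset \bigwedge^g (V \otimes \Omega)$ have norm $1$. Write $x = \sum_j x_j$, with $x_j$ in $\bigwedge^j \gamma_LV_0 \otimes \bigwedge^{g-j} \gamma_LV_1 \otimes \Omega$. Then $\|x_j\| \leq 1$ and $\|x_0\| = \|e_L\|$. The Hodge--Tate sequence is functorial, so by (\ref{TateEqn}) the image of $x$ in $\det \Lie(A/L)$ has norm $\beta = \max_j p^{-j}\|x_j\|$. Therefore $\|f_L\|(y) = \beta^k \|f\|(y_L)$. By (\ref{ApproxEqn}) we have
\[
\beta^w \leq \max(\|e_L\|^w, p^{-1}) = \max(\|H_L\|, p^{-1}),
\]
and $\beta = 1$ if $\|H_L\|(y) = 1$. Finally, $f_L$ is bounded and $Y^*$ is normal, so $f_L$ has no poles along the boundary.
\end{proof}

\subsection{Ordinary points}

Let $U_L \subset (Y^*)^{\an}$ be the locus $\|H_L\| = 1$. It is an affinoid, since it is finite over a closed unit polydisc in $\mathbb{P}^{\Sigma}$.

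\begin{lemma} \label{OrdinaryLemma}
Every closed analytic subset $D \subset U_L$ of dimension $d$ contains an ordinary point.
\end{lemma}
\begin{proof}
Let $z_1, \dots, z_d$ be coordinates on $\FL_L \cong \mathbb{A}^d_{\Zp}$. We extend them to the affine open subscheme $e_L \neq 0$ of $\LG$, and pull them back by $\pi_{\HT}$. Let $n \geq 1$. By Theorem \ref{HTThm}(2), for some $m' \geq m$ there are analytic functions $z'_i$ on the preimage $U' \subset (Y^*_{m'})^{\an}$ of $U_L$ such that $|z_i' - z_i| \leq p^{-n}$ at infinite level.

We claim that $z' = (z_1', \dots, z_d')$ is a finite map from $U'$ to the closed unit polydisc. A homomorphism of affinoid algebras is finite if and only if its reduction is finite \cite[\S 6.3.5, Theorem 1]{BGR}. Hence the reduction of $\OO(U')$ is finite over the subalgebra generated by the functions $H_{L'}/H_L$. On $\FL_L$, each $(e_{L'}/e_L)^w$ is a polynomial over $\Zp$ in the $z_i$. By (\ref{ApproxEqn}), the function $H_{L'}/H_L$ is congruent modulo $p$ to the same polynomial in the $z'_i$. So the reduction of $z'$ is finite, which proves the claim.

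The preimage of $D$ in $U'$ is closed of dimension $d$, so $z'$ maps it onto the polydisc. In particular, it contains a zero of $z'$. Thus for every $n$, the preimage of $D$ in $Y^*_{\infty}$ contains a point with $\max_i |z_i| \leq p^{-n}$. This preimage is compact, so it contains a point at which all the $z_i$ vanish. The image of that point under $\pi_{\HT}$ is $\Qp$-rational, and we conclude by Theorem \ref{HTThm}(3).
\end{proof}

\section{Semistable models} \label{ModelSection}

\subsection{The dual graph}

Fix a finite set $\Xi$ of divisorial points of $X^{\an}$. If $Z$ is an irreducible component of the special fibre of a semistable model, we write $\xi_Z$ for the unique point of the analytic generic fibre over $\Cp$ which reduces to the generic point of $Z$.

\begin{proposition} \label{ModelProp}
There are a finite extension $F/\breve{\mathbb{Q}}_p$, a projective strictly semistable $\OO_F$-scheme $\cY$ with geometrically irreducible generic fibre, and an alteration $\cY_{\Cp} \to Y^*$, such that:
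\begin{enumerate}
    \item The map to $\cA^*_0$ extends to a morphism $q \colon \cY \to \cA^*_{\OO_F}$.
    \item The $H_L$ define a morphism $\psi \colon \cY \to \mathbb{P}^{\Sigma}_{\OO_F}$. We set $\cH = \psi^*\OO(1)$.
    \item For each $L \in \Sigma$, the subsheaf $\cH_L = H_L\OO_{\cY} + p\cH$ of $\cH$ is invertible.
    \item Every point of $\Xi$ is the image of some $\xi_Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
For each $\xi \in \Xi$, choose $d$ rational functions on $X$ which are integral at $\xi$ and have algebraically independent residues. By approximation, we may assume that these functions, as well as $Y^*$ and the $H_L$, are defined over some $F$. Start with a projective $\OO_F$-model of $Y^*$. By taking closures of graphs and blowing up, we can arrange that (1)--(3) hold and that the chosen functions are morphisms to $\mathbb{P}^1$. Now apply de Jong's theorem \cite[Theorem 6.5]{deJong}, enlarging $F$. A point above $\xi$ has a reduction whose closure has dimension $d$, so it is one of the $\xi_Z$.
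\end{proof}

\begin{notation}
For a section $s$ of a power of $\omega$, set $\nu_Z(s) = -\log_p\|s\|(\xi_Z)$. Let $\ell \leq 1$ be the valuation of a uniformiser of $F$. We put
\[
b_Z(L) = \frac{\min(\nu_Z(H_L), 1)}{w}, \quad \quad I(Z) = \{ L \in \Sigma : b_Z(L) = 0 \}.
\]
Let $\Gamma$ be the graph whose vertices are the irreducible components of $\cY_{\kappa}$, two of them being adjacent if they meet. It is connected. For $I \subset \Sigma$, let $\Gamma_I$ be the full subgraph on the vertices $Z$ with $I \subset I(Z)$.
\end{notation}

The set $I(Z)$ is never empty, and $b_Z(L) \geq \ell/w$ if $L \notin I(Z)$. The line bundle $\cH$ induces the Hodge--Tate metric on $\omega^w$. Since $\cY_{\kappa}$ is reduced, the supremum of the norm of any form is attained at one of the $\xi_Z$. In particular, it lies in $|\Cp|$.

\begin{lemma} \label{GeneratorLemma}
If $L \in I(Z)$, then $H_L$ generates $\cH_L$ at every point of $Z$.
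\end{lemma}
\begin{proof}
By Nakayama's lemma, at any point either $H_L$ generates $\cH_L$, or $\cH_L = p\cH$. At a point of $Z$, the second possibility would give $\nu_Z(H_L) \geq 1$.
\end{proof}

Let $\rho \colon \FL_{\kappa} \to \mathbb{P}^{\Sigma}_{\kappa}$ be the morphism given by the sections $e_L^w$. Every closed point $y \in \cY_{\kappa}$ lifts to a $\Cp$-point lying above $Y$, and we lift its image further to a point $\tilde{y} \in Y_{\infty}^*$. By (\ref{ApproxEqn}),
\begin{equation} \label{ReductionEqn}
\psi(y) = \rho\left( \text{reduction of } \pi_{\HT}(\tilde{y}) \right).
\end{equation}

\begin{definition}
A vertex $Z$ is \emph{dominant} if $\dim \psi(Z) = d$. It is \emph{ordinary} if $\dim q(Z) = d$ and $q(Z)$ meets the ordinary locus.
\end{definition}

\begin{lemma} \label{VertexLemma}
\begin{enumerate}
    \item If $Z$ is dominant, then $I(Z) = \Sigma$, and $H_{L'}/H_L$ restricts to a non-constant rational function on $Z$ whenever $L \neq L'$.
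    \item If $Z$ is ordinary, $L \in I(Z)$ and $\|f\|_{\tau X} = 1$, then $\nu_Z(f_L) = u_f(\xi_{\tau X})$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{ReductionEqn}), $\psi(Z)$ is contained in $\rho(\FL_{\kappa})$, which is irreducible of dimension at most $d$. If $Z$ is dominant the two are equal, so (1) follows from Lemma \ref{CellLemma}. If $Z$ is ordinary, then $\xi_Z$ is an ordinary point, and it lies above $\xi_X$ by Proposition \ref{GaussProp}. So (2) follows from Lemmas \ref{GaussHeckeLemma} and \ref{UpperBoundLemma}.
\end{proof}

\subsection{Connectedness}

\begin{lemma} \label{SteinLemma}
Let $\varphi$ be either $\psi$ or $q$, let $y \in \cY_{\kappa}$ be a closed point, and let $R$ be the connected component of $\varphi^{-1}(\varphi(y))$ containing $y$. Then $R$ meets a component $Z$ with $\dim \varphi(Z) = d$.
\end{lemma}
\begin{proof}
Let $\cY \to \cY'$ be the first map in the Stein factorisation of $\varphi$. Since $\varphi$ is generically finite onto its image, $\cY'$ is normal and birational to $\cY$. The set $R$ is the fibre over a closed point $y' \in \cY'$. Choose an irreducible component of $\cY'_{\kappa}$ through $y'$. It has dimension $d$, and $\cY \to \cY'$ is an isomorphism over its generic point. We take $Z$ to be its strict transform.
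\end{proof}

\begin{proposition} \label{ConnectProp}
\begin{enumerate}
    \item For $I \subset \Sigma$, every connected component of $\Gamma_I$ contains a dominant vertex.
    \item For $L \in \Sigma$, every connected component of $\Gamma_{\{L\}}$ contains an ordinary vertex.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\cU_I \subset \cY_{\kappa}$ be the open set where $H_L$ generates $\cH$ for all $L \in I$. The vertices of $\Gamma_I$ are the components which meet $\cU_I$. Those meeting a given connected subset of $\cU_I$ all lie in one connected component of $\Gamma_I$.

For (1), let $Z$ be a vertex of $\Gamma_I$ and choose a closed point $y \in Z \cap \cU_I$. The fibre of $\psi$ through $y$ is contained in $\cU_I$, so we can apply Lemma \ref{SteinLemma} to $\psi$.

For (2), it is enough to show that every connected component $\cU$ of $\cU_{\{L\}}$ meets an ordinary vertex. The preimage of $U_L$ in $\cY_{\Cp}^{\an}$ is the set of points which reduce into $\cU_{\{L\}}$. The points which reduce into $\cU$ form an open and closed subspace of this preimage, which is therefore proper over $U_L$. Its image is a closed analytic subset of $U_L$ by Kiehl's theorem, and has dimension $d$ because the alteration is generically finite. By Lemma \ref{OrdinaryLemma}, $q(\cU)$ meets the ordinary locus. This locus is open, so we can choose a closed point $y \in \cU$ with $q(y)$ ordinary.

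Let $R$ be the connected component of $q^{-1}(q(y))$ containing $y$. Every lift of a closed point of $R$ is ordinary. By Theorem \ref{HTThm}(3) and (\ref{ReductionEqn}), $\psi(R)$ is contained in the finite set $\rho(\FL(\Fp))$. Hence $\psi$ is constant on $R$, and $R \subset \cU$. By Lemma \ref{SteinLemma} applied to $q$, the set $R$ meets an ordinary vertex.
\end{proof}

\section{Non-cancellation in the Hecke sum}

\subsection{Restriction to curves} \label{CurveSubSec}

Fix a projective embedding of $\cY$. Let $\cC$ be the intersection of $\cY$ with $d-1$ hyperplanes over $\OO_F$ whose reductions are general. By Bertini's theorem, applied to the strata of $\cY_{\kappa}$, this is a strictly semistable curve. The components of its special fibre are the smooth irreducible curves $Z \cap \cC$, and two of them meet exactly when the corresponding vertices of $\Gamma$ are adjacent. In particular, its generic fibre is geometrically connected. Let $\cK$ be the relative dualising sheaf of $\cC$. We define $\nu_Z$ on sections of $\omega^i \otimes \cK^j$ over $\cC_{\Cp}$ by using the models $\cH$ and $\cK$ at the generic point of $Z \cap \cC$.

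The curve will depend on the form under consideration. Given finitely many non-zero forms on $Y$, we choose the hyperplanes so general that:
\begin{itemize}
    \item The value of each $\nu_Z$ on each of these forms is unchanged by restriction to $\cC$.
    \item The functions in Lemma \ref{VertexLemma}(1) remain non-constant on $Z \cap \cC$.
\end{itemize}
The number of nodes on $Z \cap \cC$, and the degrees of $\cH$, $\cH_L$ and $\cK$ on it, are intersection numbers on $\cY$. So they do not depend on the choice of $\cC$. These numbers and $\ell$ are the only data about $\cC$ which enter the estimates of Appendix \ref{CurveAppendix}. For brevity, we denote the curve $Z \cap \cC$ again by $Z$.

We first record a bound which holds for all forms.

\begin{lemma} \label{CrudeLemma}
For any connected component $X \subset \Sh$ and any divisorial point $\xi \in X^{\an}$, there is a constant $C$ such that $u_f(\xi) \leq Ck$ for all non-zero forms $f$ of weight $k \geq 1$ on $X$.
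\end{lemma}
\begin{proof}
Take a model as in Proposition \ref{ModelProp} with $\xi \in \Xi$, and scale $f$ so that $\min_Z \nu_Z(f) = 0$. Lemma \ref{SlopeLemma}, applied to the section $f^w$ of $\cH^k$, gives $\nu_{Z'}(f) \leq C(\nu_Z(f) + k)$ for adjacent vertices. The result follows because $\Gamma$ is finite and connected.
\end{proof}

\subsection{A Harnack inequality}

For the rest of this section, $f$ is a form of weight $k \geq 2$ on $\tau X$ with $\|f\|_{\tau X} = 1$. It need not be an eigenform. We set
\[
\delta = u_f(\xi_{\tau X}), \quad \quad \Delta = \delta + \log k .
\]
The $f_L$ are non-zero, and we choose $\cC$ to be general for them, and for $Tf$ if $Tf \neq 0$. By Lemma \ref{UpperBoundLemma},
\begin{equation} \label{TermBoundEqn}
\nu_Z(f_L) \geq k\, b_Z(L) \geq 0 \quad \text{ for all } Z \text{ and } L.
\end{equation}

For $I \subset \Sigma$ with $n$ elements, let $W_I$ be the Wronskian on $\cC_{\Cp}$ of the sections $f_L$ with $L \in I$. It is a section of $\omega^{nk} \otimes \cK^{n(n-1)/2}$, defined up to sign, with $W_{\{L\}} = f_L$ and $W_{\varnothing} = 1$. We regard $W_I^w$ as a section, over the generic fibre, of the line bundle
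\[
\cM_I = \cK^{wn(n-1)/2} \otimes \bigotimes_{L \in I} \cH_L^k .
\]

\begin{lemma} \label{HarnackLemma}
Suppose that $W_I \neq 0$, and let $Z$ be a vertex of $\Gamma_I$.
\begin{enumerate}
    \item If $Z'$ lies in the same connected component of $\Gamma_I$, then $\nu_{Z'}(W_I) \leq C(\nu_Z(W_I) + 1)$.
    \item Let $r_I$ be the reduction along $Z$ of $W_I^w/\prod_{L \in I}H_L^k$, which is a rational section of a power of $\cK|_Z$. Then $|\ord_x r_I| \leq C(\nu_Z(W_I) + 1)$ for every closed point $x \in Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Along any component $Z''$, the valuation of $W_I^w$ with respect to $\cM_I$ is
\[
w \Big( \nu_{Z''}(W_I) - k \sum_{L \in I} b_{Z''}(L) \Big).
\]
This is non-negative by (\ref{TermBoundEqn}) and (\ref{WronskianBoundEqn}), and it equals $w\,\nu_{Z''}(W_I)$ if $Z''$ lies in $\Gamma_I$. In the latter case, Lemma \ref{GeneratorLemma} shows that $\prod_{L \in I} H_L^k$ trivialises $\bigotimes_{L \in I} \cH_L^k$ along $Z''$. So the degree of $\cM_I$ on any vertex of $\Gamma_I$ is bounded independently of $k$. Both parts now follow from Lemma \ref{SlopeLemma}, applied along a path in $\Gamma_I$ in the case of (1).
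\end{proof}

Combining this with Proposition \ref{ConnectProp}(2) and Lemma \ref{VertexLemma}(2), we obtain
\begin{equation} \label{SingleTermEqn}
\nu_Z(f_L) \leq C(\delta + 1) \quad \text{ and } \quad \delta \leq C(\nu_Z(f_L) + 1) \quad \quad \text{ whenever } L \in I(Z).
\end{equation}

\subsection{Lower bounds for Wronskians}

\begin{proposition} \label{WronskianProp}
There is a constant $c > 0$ such that, if $\Delta \leq ck$, then
\[
\nu_Z(W_I) \leq C\Delta
\]
for all $I \subset \Sigma$ and all vertices $Z$ of $\Gamma_I$. In particular, $W_I \neq 0$.
\end{proposition}
\begin{proof}
By Proposition \ref{ConnectProp}(1) and Lemma \ref{HarnackLemma}(1), it is enough to treat a dominant vertex $Z$. We use induction on $|I|$, decreasing $c$ at each of the finitely many steps. The case $I = \varnothing$ is trivial, and the case $|I| = 1$ is (\ref{SingleTermEqn}).

Suppose that $I = J \sqcup \{L, L'\}$. Put $I_1 = J \cup \{L\}$ and $I_2 = J \cup \{L'\}$. By induction, $\nu_Z(W_{I_1})$ and $\nu_Z(W_{I_2})$ are at most $C\Delta$. These two Wronskians are sections of the same line bundle, so $\Phi = W_{I_2}/W_{I_1}$ is a non-zero rational function on $\cC_{\Cp}$. Jacobi's identity (\ref{JacobiEqn}) reads
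\[
W_J \cdot W_I = \pm W_{I_1} \cdot W_{I_2} \cdot \frac{d\Phi}{\Phi} .
\]
Since $\nu_Z(W_J) \geq 0$, this gives
\begin{equation} \label{InductionEqn}
\nu_Z(W_I) \leq C\Delta + \nu_Z(d\Phi/\Phi).
\end{equation}

The function $H_{L'}/H_L$ is non-constant on the curve $Z$. Let $x$ be one of its zeros and $a$ the order of this zero, so that $1 \leq a \leq \deg \cH|_Z$. Let $\overline{\Phi}$ be the reduction of $\Phi$ along $Z$. Up to a scalar, we have
\[
\overline{\Phi}^{\,w} = \frac{r_{I_2}}{r_{I_1}} \cdot \left( \frac{H_{L'}}{H_L} \right)^k .
\]
By Lemma \ref{HarnackLemma}(2), the integer $n = \ord_x \overline{\Phi}$ therefore satisfies $|wn - ka| \leq C\Delta$. If $c$ is small enough, it follows that $0 < n \leq Ck$. Lemma \ref{ResidueLemma} then gives
\[
\nu_Z(d\Phi/\Phi) \leq v(n) \leq \log_p(Ck),
\]
and the result follows from (\ref{InductionEqn}).
\end{proof}

\begin{theorem} \label{HeckeThm}
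Let $\eta = -\log_p\|Tf\|_X \in [0, \infty]$.
\begin{enumerate}
    \item One has $\delta \leq C(\eta + 1)$.
    \item There is a constant $c > 0$ such that, if $\Delta \leq ck$, then $\nu_Z(Tf) \leq C\Delta$ for every vertex $Z$. In particular, $\eta \leq C\Delta$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), we may assume that $Tf \neq 0$. Choose $Z$ with $\nu_Z(Tf) = \eta$. Then $\nu_Z(f_L) \leq \eta$ for some $L$. If $L \in I(Z)$, we conclude by (\ref{SingleTermEqn}). Otherwise $\eta \geq k\ell/w$ by (\ref{TermBoundEqn}), and we conclude by Lemma \ref{CrudeLemma} for the component $\tau X$.

For (2), let $I = I(Z)$ and $s = \sum_{L \in I} f_L$. The Wronskian $W_I$ does not change if we replace one of its arguments by $s$. Hence (\ref{WronskianBoundEqn}), (\ref{TermBoundEqn}) and Proposition \ref{WronskianProp} give
\[
\nu_Z(s) \leq \nu_Z(W_I) \leq C\Delta
\]
on the curve $\cC$. For $L \notin I$ we have $\nu_Z(f_L) \geq k\ell/w$, which exceeds this bound if $c$ is small enough. So $Tf \neq 0$ and $\nu_Z(Tf) = \nu_Z(s) \leq C\Delta$.
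\end{proof}

\section{Equidistribution of the divisors} \label{FinalSection}

\subsection{Proof of Theorem \ref{ThmA}}

Write the components of $S$ as $X_i = \tau^iX_0$, with $i \in \mathbb{Z}/r\mathbb{Z}$. Choose a model as in Proposition \ref{ModelProp} for each of them, in such a way that the given point $\xi$ belongs to $\Xi$ for the component containing it. We may use the same constants $C$ and $c$ in Theorem \ref{HeckeThm} for all components.

Let $f$ be an eigenform of weight $k$ and slope $h$. Write $\|f\|_{X_i} = p^{-n_i}$ and $\delta_i = u_f(\xi_{X_i})$. Let $f_i$ be a scalar multiple of $f|_{X_i}$ of norm $1$. Then $Tf_{i+1}$ is a multiple of $f_i$, by a scalar of valuation
\[
\eta_i = h + n_i - n_{i+1} .
\]
By Lemma \ref{UpperBoundLemma} we have $\eta_i \geq 0$. Since $\sum_i \eta_i = rh$, it follows that $h \geq 0$ and $\eta_i \leq rh$.

For part (1), we may assume that $h < \infty$. Suppose that $\xi \in X_i^{\an}$. Theorem \ref{HeckeThm}(1), applied to $f_{i+1}$, gives $\delta_{i+1} \leq C(h + 1)$. If $\delta_{i+1} + \log k \leq ck$, we apply Theorem \ref{HeckeThm}(2) at a vertex $Z$ with $\xi_Z$ above $\xi$, and find that
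\[
u_f(\xi) \leq \eta_i + u_f(\xi) = \nu_Z(Tf_{i+1}) \leq C(h + \log k).
\]
Otherwise $k \leq C(h + \log k)$, and the bound follows from Lemma \ref{CrudeLemma}.

For part (2), put $\Delta = \max_i \delta_i + \log k$. If $\Delta > ck$, then $\min(h, k) \leq c^{-1}\Delta$. Otherwise Theorem \ref{HeckeThm}(2) gives $\eta_i \leq C\Delta$ for all $i$. As $h$ is the average of the $\eta_i$, this completes the proof. \qed

\subsection{Test forms} \label{TestSubSec}

A \emph{test form} on $X^*$ is a tuple $\alpha = (\mathcal{V}, \cM_1, \dots, \cM_{d-1})$, consisting of a vertical Cartier divisor $\mathcal{V}$ and line bundles $\cM_j$ on a flat projective model $\mathcal{X}$ of $X^*$ over $\OO_{\Cp}$. By Remark \ref{ModelMetricRemark} and the reduced fibre theorem, after pulling back to another model we may assume that $\mathcal{X}_{\kappa}$ is reduced, and that the Hodge--Tate metric on some power $\omega^a$ is induced by a line bundle $\mathcal{N}$ on $\mathcal{X}$. For a divisor $D$ on $X^*$ with closure $\overline{D}$, we use the intersection numbers of \cite{Gubler} to define
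\[
\langle D, \alpha \rangle = (\mathcal{V} \cdot \cM_1 \cdots \cM_{d-1} \cdot \overline{D}), \quad \quad \langle \theta, \alpha \rangle = \frac{1}{a}(\mathcal{V} \cdot \cM_1 \cdots \cM_{d-1} \cdot \mathcal{N}).
\]
These are the integrals of the model function attached to $\mathcal{V}$ against the Chambert-Loir measures $c_1(\cM_1) \cdots c_1(\cM_{d-1}) \wedge [D]$ and $c_1(\cM_1) \cdots c_1(\cM_{d-1}) \wedge \theta$ of \cite{CL}. If $d = 1$, convergence against test forms is weak convergence of measures on the Berkovich curve.

\begin{proof}[Proof of Corollary \ref{CorB}]
The two implications are parts (1) and (2) of Theorem \ref{ThmA}, since the points $\xi_X$ are divisorial.

For the error term, let $Z_j$ be the components of $\mathcal{X}_{\kappa}$, let $\xi_j$ be the associated divisorial points, and put $m_j = (\mathcal{V} \cdot \cM_1 \cdots \cM_{d-1} \cdot Z_j)$. We have $\sum_j m_j = 0$, because $\mathcal{V}$ is trivial on the generic fibre. As a section of $\mathcal{N}^k$, the form $f^a$ has divisor
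\[
a \cdot \overline{\Div(f)} - a \sum_j \log_p\|f\|(\xi_j) \cdot Z_j .
\]
Intersecting with $\alpha$, we find that
\[
\langle \Div(f), \alpha \rangle - k \langle \theta, \alpha \rangle = -\sum_j m_j\, u_f(\xi_j).
\]
The right-hand side is $O_{\alpha}(h(f) + \log k)$ by Theorem \ref{ThmA}(1).
\end{proof}

\subsection{Eisenstein series and multiplicities}

\begin{proof}[Proof of Corollary \ref{CorC}]
Assumption \ref{MainAssumption} holds for the Siegel datum at every prime. It is classical that $T(p)E_k = \prod_{i=1}^g(1 + p^{k-i})E_k$. So $E_k$ has slope $g(g+1)/2$ for all $k > g+1$, and (1) follows from Corollary \ref{CorB}.

For (2), view $x$ as a $\Cp$-point and choose \'etale coordinates centred at $x$. They identify a neighbourhood of $x$ with a closed polydisc of some radius $\varrho \in p^{\mathbb{Z}}$. After decreasing $\varrho$, Remark \ref{ModelMetricRemark} allows us to assume that $\omega$ has a generator of constant norm on this polydisc. Let $\xi'$ and $\xi$ be the Gauss points of the polydiscs of radius $\varrho$ and $\varrho/p$. These points are divisorial. Expanding $f$ as a power series, we see that
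\[
\|f\|(\xi) \leq p^{-\ord_x f} \|f\|(\xi') \leq p^{-\ord_x f}\|f\|_X .
\]
Hence $\ord_x f \leq u_f(\xi)$, and Theorem \ref{ThmA}(1) applies.
\end{proof}

\appendix

\section{Estimates on semistable curves} \label{CurveAppendix}

Let $\cC$ be a projective strictly semistable curve over $\OO_F$ with geometrically connected generic fibre, let $\cK$ be its relative dualising sheaf, and let $\ell$ be the valuation of a uniformiser of $F$. Let $\cM$ be a line bundle on $\cC$, and $s$ a non-zero rational section of $\cM$ over $\cC_{\Cp}$. For a component $Z$ of $\cC_{\kappa}$, we write $v_Z(s) \in \mathbb{Q}$ for the valuation of $s$ at the generic point of $Z$. Dividing $s$ by a scalar of this valuation and restricting to $Z$, we obtain a non-zero rational section $\overline{s}$ of $\cM|_Z$. We call it the \emph{reduction along $Z$}; it is well-defined up to a scalar.

We use the following facts from \cite[\S\S 2--3]{BL}. Let $x \in Z$ be a closed point. If $x$ is a smooth point of $\cC_{\kappa}$, its tube is an open disc $v(z) > 0$. If $x$ is a node joining $Z$ and $Z'$, its tube is an open annulus $0 < v(z) < \ell$. In both cases we can take $z$ to be a rational function which restricts to a uniformiser of $Z$ at $x$. Trivialise $\cM$ near $x$, and let $v_r(s)$ be the Gauss valuation of $s$ on the circle $v(z) = r$. Then
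\begin{equation} \label{SlopeEqn}
v_r(s) = v_Z(s) + r \ord_x \overline{s} \quad \text{ for all small } r > 0 .
\end{equation}
At a node, $v_r(s)$ tends to $v_{Z'}(s)$ as $r \to \ell$.

\begin{lemma} \label{SlopeLemma}
Suppose that $s$ is regular on $\cC_{\Cp}$, and that its valuation along every component is non-negative. Let $n_Z$ be the number of nodes on $Z$. Then for all closed points $x \in Z$ and all components $Z'$ meeting $Z$, one has
\[
|\ord_x \overline{s}| \leq |\deg \cM|_Z| + \ell^{-1}n_Z v_Z(s), \quad \quad v_{Z'}(s) \leq (n_Z + 1)v_Z(s) + \ell\, |\deg \cM|_Z| .
\]
\end{lemma}
\begin{proof}
On the tube of $x$ we can write $s = \sum_n c_nz^n$, so $v_r(s) = \min_n(v(c_n) + nr)$ is a concave function of $r$. If $x$ is a smooth point, only exponents $n \geq 0$ occur, and (\ref{SlopeEqn}) gives $\ord_x \overline{s} \geq 0$. If $x$ is a node joining $Z$ and $Z'$, concavity gives
\[
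0 \leq v_{Z'}(s) \leq v_Z(s) + \ell \ord_x \overline{s},
\]
so $\ord_x \overline{s} \geq -v_Z(s)/\ell$. The orders of $\overline{s}$ add up to $\deg \cM|_Z$, which proves the first inequality. The second follows by substituting the first into the last display.
\end{proof}

\begin{lemma} \label{ResidueLemma}
Let $\Phi$ be a non-zero rational function on $\cC_{\Cp}$, and suppose that its reduction along $Z$ has order $n \neq 0$ at some point $x$. Then $d\Phi/\Phi$ is a non-zero rational section of $\cK$, and $v_Z(d\Phi/\Phi) \leq v(n)$.
\end{lemma}
\begin{proof}
For small $\varepsilon$, the function $\Phi$ has no zeros or poles on the annulus $0 < v(z) < \varepsilon$. By (\ref{SlopeEqn}), it is there a constant multiple of $z^n(1 + u)$, where $|u| < 1$ at every point. The series $\log(1+u)$ converges on every closed subannulus, so
\[
\frac{d\Phi}{\Phi} = \left( n + z\frac{d}{dz}\log(1+u) \right) \frac{dz}{z} .
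\]
The Laurent series in brackets has constant term $n$. Its valuation on each circle is therefore at most $v(n)$. Since $v_Z(dz/z) = 0$, we conclude by letting $r \to 0$ in (\ref{SlopeEqn}).
\end{proof}

Finally, we recall two properties of Wronskians. Let $s_1, \dots, s_n$ be sections of a line bundle $M$ on $\cC_{\Cp}$. In terms of a local generator $s_0$ and a local coordinate $z$, their Wronskian is
\[
\Wr(s_1, \dots, s_n) = \det\left( \frac{d^{\,i-1}}{dz^{i-1}} \frac{s_j}{s_0} \right)_{1 \leq i, j \leq n} \cdot s_0^n\, (dz)^{n(n-1)/2} .
\]
This does not depend on $s_0$ or $z$, so it is a global section of $M^n \otimes \cK^{n(n-1)/2}$ over $\cC_{\Cp}$. Suppose that some power of $M$ has a model on $\cC$, which we use to define $v_Z$. If $z$ is an \'etale coordinate at the generic point of $Z$, then $d/dz$ preserves the local ring at that point, so it does not decrease $v_Z$. Hence
\begin{equation} \label{WronskianBoundEqn}
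v_Z(\Wr(s_1, \dots, s_n)) \geq \sum_j v_Z(s_j).
\end{equation}
Secondly, for a tuple $\underline{s}$ of sections and two further sections $s'$ and $s''$, Jacobi's classical identity for the minors of a determinant gives
\begin{equation} \label{JacobiEqn}
\Wr(\underline{s}) \cdot \Wr(\underline{s}, s', s'') = \Wr\big( \Wr(\underline{s}, s'), \Wr(\underline{s}, s'') \big).
\end{equation}

\begin{thebibliography}{AKW}

\bibitem[AKW]{AKW} B.~Advocaat, I.~Kiming and G.~Wiese, \emph{A conjecture of Coleman on the Eisenstein family}, available at \texttt{orbilu.uni.lu}, handle 10993/51649.

\bibitem[Ami]{Amini} O.~Amini, \emph{Equidistribution of Weierstrass points on curves over non-Archimedean fields}, arXiv:1412.0926.

\bibitem[BK]{BK} K.~Bannai and S.~Kobayashi, \emph{Integral structures on $p$-adic Fourier theory}, Ann. Inst. Fourier \textbf{66} (2016).

\bibitem[BGR]{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

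\bibitem[BL]{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Stable reduction and uniformization of abelian varieties I}, Math. Ann. \textbf{270} (1985).

\bibitem[BFJ]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Singular semipositive metrics in non-Archimedean geometry}, J. Algebraic Geom. \textbf{25} (2016).

\bibitem[BM]{BM} W.~D.~Brownawell and D.~W.~Masser, \emph{Vanishing sums in function fields}, Math. Proc. Cambridge Philos. Soc. \textbf{100} (1986).

\bibitem[Buz]{Buzzard} K.~Buzzard, \emph{Analytic continuation of overconvergent eigenforms}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[Cal]{Calegari} F.~Calegari, \emph{Congruences between modular forms}, Arizona Winter School lecture notes, 2013.

\bibitem[CS]{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

\bibitem[CL]{CL} A.~Chambert-Loir, \emph{Mesures et \'equidistribution sur les espaces de Berkovich}, J. Reine Angew. Math. \textbf{595} (2006).

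\bibitem[dJ]{deJong} A.~J.~de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[Del]{Deligne} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. \textbf{33}, Part 2 (1979).

\bibitem[Dis]{Disegni} D.~Disegni, \emph{$p$-adic equidistribution of CM points}, arXiv:1904.07743.

\bibitem[DF]{DF} H.~Donnelly and C.~Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. \textbf{93} (1988).

\bibitem[FC]{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Gub]{Gubler} W.~Gubler, \emph{Local heights of subvarieties over non-archimedean fields}, J. Reine Angew. Math. \textbf{498} (1998).

\bibitem[HMR]{HMR} S.~Herrero, R.~Menares and J.~Rivera-Letelier, \emph{$p$-Adic distribution of CM points and Hecke orbits I, II}, arXiv:2002.03232 and arXiv:2102.04865.

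\bibitem[HS]{HS} R.~Holowinsky and K.~Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. \textbf{172} (2010).

\bibitem[JLS]{JLS} J.~J\"a\"asaari, S.~Lester and A.~Saha, \emph{Mass equidistribution for Saito--Kurokawa lifts}, arXiv:2309.13009.

\bibitem[Jan]{Jantzen} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[Ka73]{Katz73} N.~M.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. \textbf{350}, Springer, 1973.

\bibitem[Ka81]{Katz81} N.~M.~Katz, \emph{Divisibilities, congruences, and Cartier duality}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{28} (1981).

\bibitem[Kis]{Kisin} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[MP]{MP} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019).

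\bibitem[Mar]{Marshall} S.~Marshall, \emph{Mass equidistribution for automorphic forms of cohomological type on $\mathrm{GL}_2$}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[PS]{PS} V.~Pilloni and B.~Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'e. \textbf{40} (2016).

\bibitem[RSD]{RSD} F.~K.~C.~Rankin and H.~P.~F.~Swinnerton-Dyer, \emph{On the zeros of Eisenstein series}, Bull. London Math. Soc. \textbf{2} (1970).

\bibitem[Rud]{Rudnick} Z.~Rudnick, \emph{On the asymptotic distribution of zeros of modular forms}, Int. Math. Res. Not. (2005).

\bibitem[Sch]{Scholze} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015); numbering as in arXiv:1306.2070.

\bibitem[Ste]{Steinberg} R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80} (1968).

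\bibitem[Von]{Vonk} J.~Vonk, \emph{Analytic modular forms over $\mathbb{R}$ and $\mathbb{Q}_p$}, seminar notes, 2020.

\end{thebibliography}

\end{document}
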